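\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{itemsep=1pt,topsep=3pt,parsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\myparagraph}[1]{\par\medskip\noindent\textbf{\boldmath #1}}

\begin{document}

\begin{flushleft}
{\huge\bf Deterministic Distributed Edge-Coloring\\ with a Constant Number of Extra Colors\par}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
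\end{center}
\vspace{0.6cm}

\begin{abstract}
We show that the edges of every simple $n$-node graph of maximum degree $\Delta$ can be colored with $\Delta+8$ colors in $\poly(\log n)$ rounds of the deterministic \LOCAL{} model. The time bound does not depend on $\Delta$. For bipartite graphs, $\Delta+2$ colors suffice. The smallest palette previously known to be reachable in polylogarithmic time for all $\Delta$ had $\Delta+\tilde O(\sqrt\Delta)$ colors, even with randomization [Chang, He, Li, Pettie, and Uitto, SODA'18]. The algorithms with smaller palettes, such as those of Ghaffari, Kuhn, Maus, and Uitto [STOC'18] and Bernshteyn [JCTB'22], take time polynomial in $\Delta$. Our main tool is a way of reweighting a nearly regular simple graph so that it falls apart into components of small diameter, while every degree changes by only a polylogarithmic additive term.
\end{abstract}

\section{Introduction \& Related Work}

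Vizing's theorem~\cite{Viz64} says that $\Delta+1$ colors suffice to color the edges of a simple graph of maximum degree $\Delta$. A basic question about local algorithms is how many more colors are needed when each edge has to choose its color by looking only at a neighborhood of polylogarithmic radius. In this paper we show that a constant number is enough.

\subsection{Background}

\myparagraph{\LOCAL{} Model.}
In Linial's model~\cite{Lin92}, the input is a simple $n$-node graph that also serves as the communication network. Nodes have distinct $O(\log n)$-bit identifiers and know $n$ and $\Delta$. In each synchronous round, they exchange messages with their neighbors. Neither message size nor local computation is restricted, and the cost of an algorithm is its number of rounds.

\myparagraph{History, From $2\Delta-1$ Colors to Vizing's Bound:}
Fischer, Ghaffari, and Kuhn~\cite{FGK17} reached the greedy bound of $2\Delta-1$ colors deterministically in polylogarithmic time, and asked how far this palette can be reduced. Ghaffari, Kuhn, Maus, and Uitto~\cite{GKMU18} obtained $(1+\eps)\Delta$ colors in $\eps^{-9}\poly(\log n)$ rounds when $\Delta\ge c\,\eps^{-1}\log\eps^{-1}\log n$, and $3\Delta/2$ colors in $\Delta^9\poly(\log n)$ rounds for all $\Delta$. Su and Vu~\cite{SV19} gave a randomized algorithm for $\Delta+2$ colors, and Bernshteyn~\cite{Ber22} a deterministic one for $\Delta+1$ colors, both in $\poly(\Delta,\log n)$ rounds. The dependence on $n$ was later improved by Christiansen~\cite{Chr23} and by Bernshteyn and Dhawan~\cite{BD25}.

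\myparagraph{Going Below $\Delta+\sqrt\Delta$ Colors in Polylogarithmic Time:}
For large $\Delta$, these time bounds are polylogarithmic only if one allows $\Delta/\poly(\log n)$ extra colors. To our knowledge, the best result in this regime is the $(\Delta+\tilde O(\sqrt\Delta))$-edge-coloring of Chang, He, Li, Pettie, and Uitto~\cite{CHLPU18}, which can be made deterministic by~\cite{GHK18,RG20}.

Each of the known methods meets an obstacle here. The random nibble has fluctuations of order $\sqrt\Delta$. Splitting the graph into subgraphs of polylogarithmic degree~\cite{GHKMSU17} loses a color in each subgraph. Finally, extending an arbitrary partial $(\Delta+c)$-edge-coloring by one edge may require recoloring a subgraph of diameter $\Omega(\frac\Delta c\log\frac{cn}\Delta)$~\cite{CHLPU18}. This leaves the following question.
\begin{center}
\emph{In polylogarithmic time, does the number of extra colors have to grow with $\Delta$?}
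\end{center}

\subsection{Our Contributions}

We show that it does not.

\begin{theorem}\label{thm:main}
There are deterministic \LOCAL{} algorithms that, in $\log^{O(1)}n$ rounds, color the edges of an $n$-node simple graph of maximum degree $\Delta$ with
\begin{itemize}
\item $\Delta+8$ colors in general, and
\item $\Delta+2$ colors if the graph is bipartite.
\end{itemize}
The bound on the number of rounds is the same for all $\Delta$.
\end{theorem}

In the terms of~\cite{GKMU18}, we obtain a $(1+\eps)\Delta$-edge-coloring for every $\eps\ge 8/\Delta$, in a time that does not depend on $\eps$. We do not reach Vizing's bound itself, and whether $\Delta+1$ colors are possible in $\poly(\log n)$ rounds remains open. The exponent of $\log n$ is a large constant that we have not optimized, and the algorithm uses large messages and heavy local computation.

\subsection{Our Method in a Nutshell}

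We design a randomized algorithm and derandomize it at the end. As in~\cite{GKMU18}, we remove one matching after another and make each of them a color class. To do so quickly, we work in polylogarithmically many phases. If the current degree is $D$, a phase finds an almost regular spanning subgraph of degree $D/\poly(\log n)$ whose components have small diameter. Each component then extracts $D/\poly(\log n)$ matchings without further communication. When a matching misses a node of maximum degree, we \emph{postpone} an edge at that node. No node gets more than six postponed edges. They are colored at the end, together with the last polylogarithmic-degree remainder.

The first difficulty is to find the subgraph. We cover the graph by overlapping clusters and let every node choose one of them. Random choices disturb the degrees by about $\sqrt D$. Inside a bipartite expander, a flow repairs this disturbance as long as the two sides have the same total demand. This is a single linear condition on the choices, and Beck--Fiala rounding satisfies it up to the contribution of polylogarithmically many nodes. In a simple graph, a node that contributes much has many neighbors, and the remaining error can be spread over them.

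The second difficulty is parity. A set of odd size with few outgoing edges can force a matching to miss a node. We choose the matchings with nearly uniform marginals, so that the uncolored graph remains spectrally close to the input graph. Away from the cluster boundaries, such a set then has at least about $\Delta$ nodes, however small $D$ has become. It costs about one postponed edge per color, which amounts to about two postponed edges at an average node over the whole run.

\subsection{Other Related Work}

\myparagraph{Faster Algorithms for Larger Palettes:}
Brandt et al.~\cite{BMNSU25} compute a $3\Delta/2$-edge-coloring in $O(\Delta^2\log n)$ rounds. For constant $\eps$, Blikstad, Maus, and de Vos~\cite{BMV26} use $(1+\eps)\Delta+O(\sqrt{\log n})$ colors and $O(\log^2n)+\tilde O(\log^2\Delta\log n)$ rounds. Davies~\cite{Dav23} obtains $\Delta+o(\Delta)$ colors in $\poly(\log\log n)$ randomized rounds.

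\myparagraph{Low-Degree Graphs:}
Brandt, Narayanan, and Nolin~\cite{BNN26} compute a $(\Delta+1)$-edge-coloring in $\poly(\Delta,\log n)$ rounds of \CONGEST{}. Bourreau, Brandt, and Narayanan~\cite{BBN26} do so for bipartite graphs in $f(\Delta)\log n$ rounds of \LOCAL{}, for a superpolynomial $f$. They also remove matchings one at a time and keep the nodes that have been missed sparse.

\myparagraph{Lower Bounds:}
Deterministic $(2\Delta-2)$-edge-coloring needs $\Omega(\log_\Delta n)$ rounds~\cite{CHLPU18}. A $(1+\eps)$-approximate maximum matching in a $\Delta$-regular graph needs $\Omega(1/(\eps\Delta))$ rounds~\cite{KPSW25}. Our matchings have accuracy about $1/\Delta$, where this bound is constant.

\myparagraph{Origins of the Tools:}
Our expander decomposition is the usual recursion on sparse cuts~\cite{KVV04}. Goel, Kapralov, and Khanna~\cite{GKK09} used a decomposition of regular bipartite graphs into few well-connected pieces to find matchings in random samples. Our two rounding lemmas are variants of known results. The first is a marginal-preserving Beck--Fiala theorem~\cite{BF81,BN16}. The second combines dependent rounding~\cite{GKPS06} with the degree-preserving sparsification along cycles of Chu et al.~\cite{CGPSSW18}.

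\section{Distributed Edge-Coloring through Local Factors}\label{sec:coloring}

This section proves Theorem~\ref{thm:main}, assuming one lemma whose proof takes up Sections~\ref{sec:factor}--\ref{sec:rounding}.

\paragraph{Notation.}
Throughout,
\[
L=\lceil\log_2n\rceil\qquad\text{and}\qquad\Lambda=L^{50}.
\]
Asymptotic notation refers to $n\to\infty$. We assume that $n$ is large, since graphs of bounded size can be colored by brute force. An event holds \emph{w.h.p.} if it has probability $1-e^{-\Omega(L^2)}$. We take union bounds over $\poly(n)$ such events without comment. Changing a $\poly(n)$-bounded random variable when such an event fails changes its expectation by only $n^{-\omega(1)}$.

We write $N^r(S)$ for the set of nodes within distance $r$ of $S$. The \emph{weak diameter} of a node set is the largest distance between two of its nodes in the surrounding graph. For an edge weighting $x$, let $x(v)$ be the total weight at $v$, let $A_x$ be the weighted adjacency matrix, and let $x(S,S')=\one_S^{\top}A_x\one_{S'}$. Graphs and edge sets are treated as $0/1$ weightings. The spectral norm is $\|\cdot\|$, and $\|\cdot\|_\infty$ is the largest $\ell_1$-norm of a row. Symmetric matrices satisfy $\|X\|\le\|X\|_\infty$.

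\paragraph{Black-Box Subroutines.}
We use four known distributed results.
\begin{enumerate}[label=(B\arabic*)]
\item \cite{Ber22} A $(\Delta+1)$-edge-coloring can be computed deterministically in $\poly(\Delta,L)$ rounds.
\item \cite{RG20} For $r\ge1$, in $r\poly(L)$ rounds one can partition the nodes into parts of weak diameter $r\poly(L)$ and arrange the parts in $O(L)$ classes, so that any two parts of one class are at distance more than $r$.
\item \cite{MPX13} For $r\ge 1$ and $\beta\in(0,1)$, in $O(rL^2/\beta)$ rounds one can compute a random partition of the nodes into parts that w.h.p.\ have weak diameter $O(rL^2/\beta)$, so that each ball $N^r(v)$ lies in a single part with probability at least $1-\beta$. (Use exponential shifts of rate $\beta/(4r)$.)
\item \cite{GHK18,RG20} If a problem is checkable in $O(1)$ rounds and has a randomized $\poly(L)$-round algorithm that succeeds w.h.p., then it has a deterministic $\poly(L)$-round algorithm.
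\end{enumerate}
We also use two tail bounds, besides the usual Chernoff bound.
\begin{enumerate}[label=(T\arabic*)]
\item Let $X_1,X_2,\dots\in[0,b]$ be an adapted sequence whose conditional expectations always sum to at most $m$. Then $\sum_iX_i\le(1+1/L)m+L^3b$ w.h.p. This follows from $\E e^{\lambda X/b}\le e^{(\lambda+\lambda^2)\E X/b}$ with $\lambda=1/L$.
\item (Matrix Azuma inequality \cite[Theorem 7.1]{Tro12}.) Let $X_1,X_2,\dots$ be a martingale difference sequence of symmetric matrices of dimension $\poly(n)$, with $X_i^2\preceq Y_i^2$ for fixed symmetric matrices $Y_i$. Let $\sigma^2=\|\sum_iY_i^2\|$. Then $\|\sum_iX_i\|\le L\sigma$ w.h.p. This includes the scalar case.
\end{enumerate}

\paragraph{Algorithm Outline.}
Until Section~\ref{sec:runtime}, the input $G_0$ is $\Delta$-regular and $\Delta$ is even. Every edge is either colored, or postponed, or belongs to the \emph{working graph} $G$. The postponed edges form two sets: a matching $F_1$, and a graph $F_2$ of maximum degree at most $5$. The nodes covered by $F_1$ are called \emph{marked}.

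At the start of a phase, $\Delta-D$ colors have been used, for an even number $D$, and $G$ has maximum degree at most $D$. A node loses at most one edge per color and at most six postponed edges. Hence all degrees in $G$ lie in $[D-6,D]$. We run phases as long as $D\ge\Lambda^{10}$. In a phase,
\[
d\text{ is the largest even integer}\le D/\Lambda^4,\qquad k\text{ is the largest even integer}\le d/L.
\]
The phase uses $k$ colors and replaces $D$ by $D-k$. There are therefore $O(L^2\Lambda^4)$ phases. Within a phase, $G$ always denotes the working graph at its start, and neighbors and distances refer to $G$ unless stated otherwise.

For the analysis, every node has a \emph{charge}, which is initially zero and is defined below. We will show that w.h.p.\ the following hold at the start of every phase.
\begin{enumerate}[label=(I\arabic*)]
\item $\|A_G/D-A_{G_0}/\Delta\|\le1/L$.
\item Every node has at most $D/(L\Lambda)$ marked neighbors.
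\item Every node has charge at most $1.01\Delta$.
\end{enumerate}

A phase begins with the following lemma, which is proved in Section~\ref{sec:factor}. One should think of $B$ as the overlap between clusters.

\begin{lemma}[\textbf{The Local Factor Lemma}]\label{lem:factor}
Let $G$ be a simple graph with all degrees in $[D-6,D]$, where $D\ge\Lambda^{10}$. Assume that (I2) holds, and that $D$ is even or $G$ is bipartite. In $\poly(L)$ rounds, a randomized algorithm computes a node set $B$, a matching $F'$, edge weights $z$, and a spanning subgraph $H\subseteq G-F'$ such that w.h.p.:
\begin{enumerate}[label=(\alph*)]
\item The components of $H$ have weak diameter $\poly(L)$. The maximum degree of $H$ is at most $d$, and that of $G-F'-H$ is at most $D-d$.
\item The nodes covered by $F'$ are unmarked and lie in $N^3(B)$. Every node is adjacent to at most $7D/\Lambda^2$ of them.
\item $0\le z(e)\le2\Lambda d/D$ for all edges, and $z(v)\le d$ for all nodes. If $e$ has an end outside $N^3(B)$, then $z(e)=d/D$.
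\item $\|A_H-A_z\|\le d/L$.
\end{enumerate}
Moreover, $\Pr[v\in N^5(B)]\le\Lambda^{-5}$ for every node $v$. Given $B$, $F'$, and $z$, each edge $e$ lies in $H$ with probability $z(e)$.
\end{lemma}

We add $F'$ to $F_1$. The rest of the phase takes place inside the components of $H$.

\subsection{Extracting Matchings from the Factor}\label{sec:extract}

Let $H_0=H$ and $d_j=d-j$. Step $j\in\{0,\dots,k-1\}$ starts with a graph $H_j$ of maximum degree at most $d_j$. It colors one matching and postpones some edges. We first describe the sets that obstruct a good matching.

\begin{definition}
Let $g(S)=d_j|S|-2|E(H_j[S])|$. A nonempty node set $S$, of either parity, is \emph{overfull} if $g(S)<d_j$. An \emph{obstacle} is an inclusion-minimal overfull set.
\end{definition}

\begin{lemma}\label{lem:disjoint}
The obstacles are pairwise disjoint, and each of them lies in one component of $H$.
\end{lemma}
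\begin{proof}
The value $g(S)$ is the number of edges of $H_j$ leaving $S$, plus the sum of the nonnegative terms $d_j-\deg_{H_j}(v)$ over $v\in S$. Hence
\[
g(S\setminus S')+g(S'\setminus S)\le g(S)+g(S').
\]
If two distinct obstacles intersected, both differences would be nonempty proper subsets, and one of them would be overfull. This contradicts minimality. The second claim holds because $g$ is nonnegative and additive over the components of $H_j[S]$.
\end{proof}

An obstacle $S$ is a \emph{boundary} obstacle if $|S\cap N^3(B)|\ge|S|/\sqrt L$, and an \emph{interior} obstacle otherwise. A node $u\in S$ is \emph{central} in $S$ if at least $0.99\Delta$ of its neighbors in the input graph $G_0$ lie in $S$. An edge of $H_j[S]$ is \emph{eligible} in the following two cases:
\begin{itemize}
\item $S$ is a boundary obstacle, both ends are unmarked, and at least one end lies in $N^3(B)$;
\item $S$ is an interior obstacle, and both ends are central in $S$ and have degree at most $4$ in $F_2$.
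\end{itemize}

\myparagraph{Algorithm for Step $j$:}
\begin{enumerate}
\item In every obstacle $S$, fix a matching of at least $D/(L\Lambda)\ge d$ eligible edges (see Lemma~\ref{lem:eligible}). Independently for each $S$, let $Q_S$ be a uniformly random set of $\lceil d_j/2\rceil$ of these edges. The union $Q$ of the sets $Q_S$ is a matching by Lemma~\ref{lem:disjoint}.
\item Draw a random matching $M$ of $H_j-Q$ that contains each edge of $H_j-Q$ with probability exactly $1/d_j$. Give $M$ the next color.
\item Postpone every edge of $Q$ that has an end of degree $d_j$ in $H_j$ which $M$ misses. Edges postponed from boundary obstacles go to $F_1$. Edges postponed from an interior obstacle $S$ go to $F_2$, and each of them adds $1$ to the charge of \emph{every} node of $S$.
\item Obtain $H_{j+1}$ from $H_j$ by deleting $M$ and the postponed edges.
\end{enumerate}

The distribution of $M$ exists for the following reason. Deleting edges never decreases $g$. Every overfull set contains an obstacle, so deleting $Q$ raises its value by at least $d_j$. Thus every nonempty set $S$ spans at most $d_j(|S|-1)/2$ edges of $H_j-Q$. By Edmonds' theorem~\cite{Edm65}, a nonnegative edge weighting is a convex combination of matchings if every node has weight at most $1$ and every odd set $S$ spans weight at most $(|S|-1)/2$. The constant weighting $1/d_j$ on $H_j-Q$ satisfies both conditions. Each component of $H$ draws its own part of $M$.

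Consider a node of degree $d_j$ in $H_j$. If $Q$ does not cover it, then $M$ covers it with probability $1$. If $Q$ covers it, then $M$ misses it with probability $1/d_j$, and in that case its edge in $Q$ is postponed. So $H_{j+1}$ has maximum degree at most $d_{j+1}$, and
\begin{equation}\label{eq:postpone}
\text{given $Q$, each edge of $Q$ is postponed with probability at most $2/d_j$.}
\end{equation}
Eligibility ensures that $F_1$ remains a matching and that $F_2$ keeps maximum degree at most $5$. The next working graph is $G'=(G-F'-H)\cup H_k$. Its maximum degree is at most $(D-d)+(d-k)=D-k$, as required.

We now show that there are enough eligible edges.

\begin{lemma}\label{lem:eligible}
Assume (I1) and properties (a)--(d) of Lemma~\ref{lem:factor}. Suppose that before step $j$, every node has at most $2D/(L\Lambda)$ marked neighbors and charge at most $1.02\Delta$. Then every obstacle $S$ contains a matching of at least $D/(L\Lambda)$ eligible edges.
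\end{lemma}
\begin{proof}
The simple graph $H_j[S]$ has more than $d_j(|S|-1)/2$ edges, so $|S|>d_j\ge L$. By (d),
\begin{equation}\label{eq:closed}
z(S,S)\ \ge\ d_j(|S|-1)-d|S|/L\ \ge\ (1-3/L)\,d|S|.
\end{equation}
Since $z(S,S)\le|S|^2\cdot2\Lambda d/D$, we get $|S|\ge D/(3\Lambda)$. Any $m$ edges of $H$ contain a matching of size at least $m/(2d)$. It therefore suffices to find $\Omega(d|S|/\sqrt L)$ eligible edges.

\medskip\noindent\emph{Boundary obstacles.}
Let $W$ be the set of marked nodes in $S$. The terms $d-z(\{v\},S)$, for $v\in S$, are nonnegative, and by \eqref{eq:closed} they sum to at most $3d|S|/L$. Hence
\[
d|W|-\frac{3d|S|}L\ \le\ z(W,S)\ =\ z(S,W)\ \le\ |S|\cdot\frac{2D}{L\Lambda}\cdot\frac{2\Lambda d}D .
\]
This gives $|W|\le7|S|/L$. As $g(S)<d_j$, at least $d_j(|S\cap N^3(B)|-1)/2=\Omega(d|S|/\sqrt L)$ edges of $H_j[S]$ have an end in $N^3(B)$. At most $7d|S|/L$ of them have a marked end, and the others are eligible.

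\medskip\noindent\emph{Interior obstacles.}
The rows of $A_z/d$ and $A_G/D$ agree outside $N^3(B)$. By \eqref{eq:closed} and (I1),
\[
\frac{\one_S^\top A_{G_0}\one_S}{\Delta}\ \ge\ \frac{z(S,S)}d-|S\cap N^3(B)|-\frac{|S|}L\ \ge\ (1-o(1))|S|.
\]
So all but $o(|S|)$ nodes of $S$ are central.

Let $e\in F_2$ have an end $u$ that is central in $S$. The edge $e$ was postponed from an earlier interior obstacle $S'$, in which $u$ was also central. Thus $|S\cap S'|\ge0.98\Delta$, and $e$ added at least $0.98\Delta$ to the total charge of $S$. That total is at most $1.02\Delta|S|$. Hence the $F_2$-degrees of the central nodes sum to at most
\[
2\cdot\frac{1.02\Delta|S|}{0.98\Delta}\ \le\ 2.1|S|.
\]
At most $0.42|S|$ central nodes therefore have $F_2$-degree $5$, and at most $0.43|S|$ nodes of $S$ are non-central or have $F_2$-degree $5$. The number of eligible edges is at least $d_j(|S|-1)/2-0.43\,d_j|S|=\Omega(d|S|)$.
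\end{proof}

\subsection{Maintaining the Invariants}

We first analyze a single phase, and then sum over the phases.

\begin{lemma}\label{lem:phase}
Condition on any history for which (I1)--(I3) hold at the start of a phase.
\begin{enumerate}[label=(\roman*)]
\item W.h.p.\ the phase \emph{succeeds}: properties (a)--(d) hold, all $k$ steps can be carried out, and every node gains at most $8D/\Lambda^2$ marked neighbors. In this case, nodes outside $N^5(B)$ gain none.
\item Let $X=A_{G'}/(D-k)-A_G/D$ if the phase succeeds, and $X=0$ otherwise. Then
\[
\|X\|_\infty=O\big(1/(L\Lambda^4)\big)\qquad\text{and}\qquad\|\E X\|_\infty=O(\Lambda^{-9}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Assume (a)--(d), and run the steps for as long as the hypotheses of Lemma~\ref{lem:eligible} hold. Fix a node $v$.

In each step, $v$ lies in at most one obstacle. By \eqref{eq:postpone}, its charge grows by at most $d$, and in conditional expectation by at most
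\begin{equation}\label{eq:charge}
\lceil d_j/2\rceil\cdot 2/d_j\ \le\ 1+1/L .
\end{equation}
By (T1), w.h.p.\ it grows by at most $2k+L^3d\le0.01\Delta$ during the phase.

Let $Y_j$ be the number of neighbors of $v$ covered by $Q$ in step $j$. Each node is covered with probability at most $dL\Lambda/D$. The obstacles contribute independently, and each contributes at most $d$. By (T1), w.h.p.\ $Y_j\le2dL\Lambda$; stop the analysis if this fails. Given $Q$, the number of neighbors of $v$ that become marked in step $j$ is at most $Y_j$, and its expectation is at most $2Y_j/d_j$. By (T1) again, w.h.p.\ all steps together mark $O(L^4\Lambda d)\le D/\Lambda^2$ neighbors of $v$. Together with $F'$, this makes at most $8D/\Lambda^2$.

By (I2) and (I3), the hypotheses of Lemma~\ref{lem:eligible} thus hold throughout the phase, w.h.p. Every newly marked node lies in $N^4(B)$, which gives the last claim.

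\medskip
(ii) Let $R=F'\cup(H-H_k)$ be the set of edges that leave the working graph. On success,
\[
X=\frac{(k/D)A_G-A_R}{D-k}.
\]
The first bound follows because $R$ has maximum degree at most $k+6$.

For the second bound, the failure event contributes only $n^{-\omega(1)}$. We write $O_\infty(s)$ for a matrix with $\|\cdot\|_\infty=O(s)$. In step $j$, given $Q$, we have $\E A_M=(A_{H_j}-A_Q)/d_j$. Since $Q$ is a matching, \eqref{eq:postpone} yields
\[
\E\Big[\frac{A_{H_{j+1}}}{d_{j+1}}\ \Big|\ \text{the history before step }j\Big]=\frac{A_{H_j}}{d_j}+O_\infty(d^{-2}).
\]
Summing over $j$ and using $\E[A_H\mid B,F',z]=A_z$, we obtain
\[
\E A_R=(k/d)\,\E A_z+O_\infty(1).
\]
Row $v$ of $(k/D)A_G-(k/d)A_z$ has $\ell_1$-norm at most $2k$. It is zero unless $v\in N^3(B)$, which has probability at most $\Lambda^{-5}$. Hence $\|\E X\|_\infty=O((1+k\Lambda^{-5})/D)=O(\Lambda^{-9})$.
\end{proof}

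\begin{lemma}\label{lem:invariants}
W.h.p., (I1)--(I3) hold at the start of every phase and all phases succeed.
\end{lemma}
\begin{proof}
The invariants hold initially. Stop the process when a phase fails or an invariant is violated, and set all later increments to zero. By Lemma~\ref{lem:phase}, w.h.p.\ no executed phase fails. It remains to show that w.h.p.\ the invariants hold after every successful phase.

Let $W_t$ be the matrix $A_G/D$ at the start of phase $t=0,1,\dots$, and let $X_t$ be the increment from Lemma~\ref{lem:phase}(ii). Recall that there are $T=O(L^2\Lambda^4)$ phases.

\medskip\noindent\emph{(I1).}
Subtract from each $X_t$ its conditional expectation and apply (T2). W.h.p., for all $t$,
\begin{equation}\label{eq:azuma}
\|W_t-W_0\|\ \le\ O\Big(\frac{L\sqrt T}{L\Lambda^4}\Big)+O(T\Lambda^{-9})\ =\ O(L/\Lambda^2)\ \le\ 1/L.
\end{equation}

\noindent\emph{(I2).}
Let $s_t$ be the indicator vector of the nodes marked before phase $t$. We have to show that $(W_ts_t)(v)\le1/(L\Lambda)$. We have $s_0=0$ and
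\[
W_{t+1}s_{t+1}-W_ts_t=X_ts_t+W_{t+1}(s_{t+1}-s_t).
\]
The vector $s_t$ is fixed before phase $t$, so the scalar $(X_ts_t)(v)$ obeys both bounds of Lemma~\ref{lem:phase}(ii). As in \eqref{eq:azuma}, its partial sums are $O(L/\Lambda^2)$ w.h.p.

The second term is $O(\Lambda^{-2})$ at $v$, and it vanishes unless $v\in N^5(B)$ in phase $t$. Since $T\Lambda^{-5}\le1$, (T1) shows that w.h.p.\ this happens in at most $2L^3$ phases. Altogether, $(W_ts_t)(v)=O(L^3/\Lambda^2)\le1/(L\Lambda)$.

\medskip\noindent\emph{(I3).}
The whole run has at most $\Delta$ steps, and each adds at most $\Delta/\Lambda^4$ to the charge of a node. By \eqref{eq:charge} and (T1), w.h.p.\ every charge stays below $(1+1/L)^2\Delta+L^3\Delta/\Lambda^4\le1.01\Delta$.
\end{proof}

\subsection{Number of Colors and Runtime}\label{sec:runtime}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Delta'\in\{\Delta,\Delta+1\}$ be even. Take $2\Delta'$ disjoint copies of the input graph. For each node $v$, join its first $\Delta'$ copies to its last $\Delta'$ copies by a simple $(\Delta'-\deg(v))$-regular bipartite graph. The result $G_0$ is simple and $\Delta'$-regular, and has at most $2n^2$ nodes. Every node can simulate its own copies, so it suffices to color $G_0$.

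Run the phases on $G_0$ until $D<\Lambda^{10}$. By Lemma~\ref{lem:invariants}, w.h.p.\ they all succeed. They use $\Delta'-D$ colors. The uncolored graph $G\cup F_1\cup F_2$ has maximum degree at most $D+6$, and (B1) colors it with $D+7$ new colors in $\poly(L)$ rounds. The total number of colors is $\Delta'+7\le\Delta+8$.

In a phase, each component of $H$ collects the states and the $G_0$-adjacency lists of its nodes at a leader, which performs all $k$ steps. By Lemma~\ref{lem:factor}, a phase thus takes $\poly(L)$ rounds, and there are $\poly(L)$ phases. We abort any computation that exceeds these bounds. An edge-coloring is checkable in one round, so (B4) makes the algorithm deterministic.

If the input is bipartite, we take $\Delta'=\Delta$. Then $G_0$ is bipartite, as one sees by swapping the two sides in the last $\Delta'$ copies, and Lemma~\ref{lem:factor} applies for either parity of $D$. In a bipartite graph, the degree constraints alone make the weighting $1/d_j$ a convex combination of matchings. We may therefore take $Q=\emptyset$ in every step. The analysis still applies, and $F_2$ stays empty. The last graph has maximum degree at most $D+1$, so we use $\Delta+2$ colors.
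\end{proof}

\section{Proof of The Local Factor Lemma (Lemma~\ref{lem:factor})}\label{sec:factor}

We start from a fractional solution with a small additive error. This is the main ingredient of the paper, and it is proved in Section~\ref{sec:local}.

\begin{lemma}[\textbf{The Localization Lemma}]\label{lem:local}
Let $G$ be a simple graph with all degrees in $[D-6,D]$, where $D\ge24$. In $\poly(L)$ rounds, a randomized algorithm computes a node set $B$ and edge weights $y\colon E\to[0,\Lambda]$ such that w.h.p.:
\begin{enumerate}[label=(\roman*)]
\item every component of the support of $y$ has weak diameter $\poly(L)$;
\item $y(e)=1$ whenever $e$ has an end outside $B$;
\item $|y(v)-D|\le\Lambda$ for every node $v$.
\end{enumerate}
Moreover, $\Pr[v\in N^5(B)]\le\Lambda^{-5}$ for every node $v$.
\end{lemma}

We also need two centralized rounding lemmas, which are proved in Section~\ref{sec:rounding}.

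\begin{lemma}\label{lem:bf}
Suppose that each of finitely many items $i$ has a distribution $p_i$ on a finite set of options. Consider a family of functions $f(c)=\sum_if_i(c_i)$ of the chosen options, where $|f_i|\le b_f$. Suppose that for each item $i$, at most $t$ of the functions have $f_i\not\equiv0$. Then there is a random choice $c$ such that each $c_i$ has distribution $p_i$, and always $|f(c)-\E f(c)|\le2tb_f$ for all $f$.
\end{lemma}

\begin{lemma}\label{lem:round}
Let $z\colon E\to[0,1]$ be weights on a simple bipartite graph with at most $2n$ nodes. Let $d\ge1$ be an integer with $z(a)\le d$ for all nodes $a$. There is a random edge set $H$ such that $\Pr[e\in H]=z(e)$, always $\deg_H(a)\in\{\lfloor z(a)\rfloor,\lceil z(a)\rceil\}$, and w.h.p.\ $\|A_H-A_z\|=O(L\sqrt d)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Compute $B$ and $y$ with Lemma~\ref{lem:local}, and let every node within distance $3$ of $B$ learn its distance to $B$. Everything else is done separately in each component of the support of $y$, and so takes $\poly(L)$ rounds. We first treat the case that $D$ is even.

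\myparagraph{Ports.}
Use Euler tours to orient the edges that have an end outside $B$, so that in-degree and out-degree differ by at most $1$ at every node. Orient the other edges of the support with Lemma~\ref{lem:bf}. Here the items are the edges, both directions have probability $1/2$, and the function of a node is its outgoing minus its incoming $y$-weight. With $t=2$, this difference is at most $4\Lambda$ in absolute value.

Split every node into two \emph{ports}, one holding its outgoing edges and one holding its incoming edges. The support of $y$ becomes a simple bipartite graph on the ports. Let $z_0=(d/D)y$. Every edge has weight $z_0(e)\le\Lambda d/D\le\Lambda^{-3}$, and every port $a$ has weight
\[
z_0(a)=d/2\pm O(\Lambda^{-3}).
\]
Since $D$ is even, a port of a node outside $B$ has at most $D/2$ edges, all of weight $d/D$. For such a port, $z_0(a)\le d/2$, with equality if it has $D/2$ edges.

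\myparagraph{The Matching $F'$.}
Let $\rho=\Lambda^{-2}$. Every unmarked node independently labels at most one of its ports, in such a way that each port is \emph{red} with probability $\rho$ and \emph{blue} with probability $2\rho$. By (I2), the edges from a port to marked nodes have total weight at most $d/L$. The Chernoff bound therefore shows that w.h.p.\ every port has weight
\[
(1\pm o(1))\rho d/2\ \text{ toward red ports}\qquad\text{and}\qquad(1\pm o(1))\rho d\ \text{ toward blue ports},
\]
and that every node has at most $7\rho D$ neighbors with a label.

Let $U$ be the set of red ports of nodes in $N^2(B)$. A set $U'\subseteq U$ sends weight at least $(1-o(1))\rho d|U'|$ to blue ports, and a blue port receives at most $(1+o(1))\rho d/2$ of it. By Hall's theorem, the support contains a matching $F'$ from all of $U$ to blue ports. A node has at most one label, so $F'$ is also a matching of $G$. This proves (b).

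\myparagraph{The Weights $z$.}
We move the errors to the ports covered by $F'$. Obtain $z$ from $z_0$ in three steps.
\begin{enumerate}
\item Multiply the weight of every edge between two ports of $U$ by $1-1/(\rho d)$.
\item For every port $a\notin U$ of a node in $B$, multiply the weights of the edges from $a$ to $U$ by the common factor that gives $a$ weight exactly $d/2$.
\item Set the weights of the edges of $F'$ to zero.
\end{enumerate}
The factors in Step~2 are $1\pm O(\Lambda^{-3}/(\rho d))=1\pm O(1/(\Lambda d))$, and they apply to disjoint sets of edges.

Consider a port in $U$. If its node lies in $N^1(B)$, then all its red neighbors are in $U$. So it loses $1/2\pm o(1)$ in Step~1, and it changes by $O(1/\Lambda)$ in Step~2. Otherwise, it starts with weight at most $d/2$, loses at most $1/2+o(1)$ in Step~1, and is not affected by Step~2. A port outside $U$ whose node is outside $B$ is affected by neither step. Step~3 costs every port $o(1)$.

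It follows that $z(a)\in[d/2-1,d/2]$ for all ports $a$. Moreover, $z(a)=d/2$ unless
\begin{equation}\label{eq:exception}
\text{$a$ is covered by $F'$, or $a$ belongs to a node outside $B$ and has fewer than $D/2$ edges.}
\end{equation}
All modified edges have both ends in $N^3(B)$. This proves (c).

\myparagraph{The Graph $H$.}
Apply Lemma~\ref{lem:round} to $z$ on the port graph, and merge the two ports of each node again. Merging at most doubles the spectral error, so $\|A_H-A_z\|=O(L\sqrt d)\le d/L$. This is (d).

Every port has degree $d/2$ in $H$, except that ports as in \eqref{eq:exception} may have degree $d/2-1$. A node $v\notin B$ has at most $D-\deg_G(v)$ ports with fewer than $D/2$ edges. Hence every node $v$ satisfies
\[
0\ \le\ d-\deg_H(v)\ \le\ \deg_{F'}(v)+D-\deg_G(v).
\]
This gives both degree bounds in (a). The diameter bound holds because $H$ lies in the support of $y$.

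\myparagraph{Bipartite Graphs.}
If $G$ is bipartite, no orientation is needed, and every node is a single port. The same proof applies for either parity of $D$, with $d$ and $D$ in place of $d/2$ and $D/2$. The weights toward red and blue ports double, so we use the factor $1-1/(2\rho d)$ in Step~1.
\end{proof}

\section{Proof of The Localization Lemma (Lemma~\ref{lem:local})}\label{sec:local}

In Section~\ref{sec:cover}, we cover the graph by clusters of large minimum degree. In Section~\ref{sec:choose}, every node chooses one of its clusters. In Section~\ref{sec:repair}, we reweight the edges whose ends made the same choice. The parameters are
\[
\mu=L^2,\qquad\gamma=L^{-5},\qquad K=L^{32},\qquad\delta=L^{43}.
\]

\subsection{Covering the Graph by Dense Clusters}\label{sec:cover}

The \emph{core} of a node set $W$ is what remains after repeatedly deleting a node that has fewer than $D/4$ neighbors among the remaining nodes of $W$. Let $r=L+2$.

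\begin{lemma}\label{lem:core}
If $N^r(v)\subseteq W$, then $v$ and all its neighbors lie in the core of $W$.
\end{lemma}
\begin{proof}
Let $Y_i$ be the set of deleted nodes at distance at least $i$ from $V\setminus W$. For $i\ge2$, a node of $Y_i$ has more than $D-6-D/4\ge D/2$ neighbors that were deleted before it, and they lie in $Y_{i-1}$. A node of $Y_{i-1}$ has fewer than $D/4$ neighbors that were deleted after it. Hence $|Y_i|\le|Y_{i-1}|/2$, and $Y_{L+2}$ is empty.
\end{proof}

Apply (B3) with radius $2r+6$ and $\beta=\Lambda^{-5}$. The cores of the parts are the \emph{primary clusters}. Let $X$ be the set of nodes $v$ for which $N^r(v)$ is not contained in one part. Next apply (B2) with distance $2r$. For each of its parts $W$, the core of $N^r(W\cap X)$ is a \emph{secondary cluster}.

Every cluster has weak diameter $\poly(L)$ and induces a graph of minimum degree at least $D/4$. Secondary clusters from the same class are disjoint, so a node lies in $O(L)$ clusters. By Lemma~\ref{lem:core}, every edge lies inside some cluster.

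Call a node \emph{shared} if it lies in more than one cluster. Let $B$ consist of the shared nodes and their neighbors. Shared nodes lie in $N^r(X)$. So if $v\in N^5(B)$, then $N^{2r+6}(v)$ is not contained in one part of the first partition. This proves $\Pr[v\in N^5(B)]\le\Lambda^{-5}$.

\myparagraph{Fractional Membership.}
Let $w(e)$ be the reciprocal of the number of clusters that contain the edge $e$. Let $w_C(v)$ be the total weight of the edges at $v$ inside the cluster $C$. Then
\[
p_v(C)=w_C(v)/\deg(v)
\]
is a probability distribution on the clusters containing $v$. Both $w(e)$ and $p_v(C)$ are $\Omega(1/L)$, so they lie in $[1/\mu,1]$.

We replace each cluster $C$ by its bipartite double cover. A node $v\in C$ has two \emph{copies} $(v,C,+)$ and $(v,C,-)$. An edge $uv$ of $C$ has two \emph{lifts} of weight $w(uv)$, each joining copies of $u$ and $v$ of opposite signs. We write $\sgn(a)=\pm1$ for the sign of a copy $a$. A lift is \emph{active} if $u$ or $v$ is shared.

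\myparagraph{Expander Pieces.}
The \emph{volume} of a set in a weighted graph is the sum of its weighted degrees. The graph has \emph{conductance} at least $\phi$ if every cut has weight at least $\phi$ times the smaller of the volumes of its two sides.

\begin{lemma}\label{lem:pieces}
The active lifts of a cluster can be partitioned into subgraphs, called \emph{pieces}, and a set of directed \emph{loose} edges, such that:
\begin{itemize}
\item every piece has conductance at least $L^{-2}$ and minimum weighted degree at least $\delta$;
\item every copy lies in $O(L)$ pieces, and its outgoing loose edges have total weight $O(L\delta)$.
\end{itemize}
\end{lemma}
\begin{proof}
We work in passes. A pass starts with one part, consisting of all copies and all edges not yet assigned. It applies the following rules for as long as possible.
\begin{itemize}
\item If a copy has weighted degree less than $\delta$ in its part, remove it. Its edges in the part become loose and are directed away from it.
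\item If a part has a cut violating the conductance bound, split the part. The cut edges are deferred to the next pass.
\end{itemize}
The parts that remain become pieces. In one pass, a copy joins at most one piece and gets outgoing weight less than $\delta$.

Charge the weight of each cut to the edge ends on its side of smaller volume, in proportion to their weights. Each time an edge end is charged, the volume of its part at least halves. Positive volumes lie in $[1/\mu,2n^2]$, so this happens $O(L)$ times. A pass therefore defers only an $O(L\cdot L^{-2})$ fraction of the weight, and $O(L)$ passes suffice.
\end{proof}

Each cluster computes its decomposition at a leader. We write $w_P(a)$ for the weighted degree of the copy $a$ in the piece $P$, and $w_P^*$ for the largest such degree.

\subsection{Choosing Clusters while Keeping the Pieces Balanced}\label{sec:choose}

Every node $v$ will choose a cluster $C(v)$ with distribution $p_v$. For a copy $a=(v,C,\pm)$, let $Z_a=1/p_v(C)$ if $C(v)=C$, and $Z_a=0$ otherwise. Thus $\E Z_a=1$ and $0\le Z_a\le\mu$. The \emph{imbalance} of a piece $P$ is
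\[
I_P=\sum_{a\in P}\sgn(a)\,Z_a\,w_P(a).
\]
Since $P$ is bipartite, $\E I_P=0$. The choices have to be correlated enough to make $I_P$ very small, and independent enough to give concentration. We achieve both by rounding in $K$ independent groups.

\myparagraph{Groups.}
Every node joins one of $K$ groups, uniformly and independently, and its copies belong to the same group. A \emph{bundle} at a copy $a$ is either the set of its edges in one piece, or the set of its incoming loose edges, provided that these have total weight at least $\delta$.

Every bundle has weight at least $\delta=L^{11}K$. Its edges have weight at most $1$ and lead to copies of distinct nodes. By (T1), w.h.p.
\begin{equation}\label{eq:groups}
\text{in every bundle, at most a $2/K$ fraction of the weight leads to any one group.}
\end{equation}
From now on, we fix groups with this property.

\myparagraph{Choices.}
Apply (B2) with a distance that bounds the weak diameter of all clusters. Each cluster then meets only $O(L)$ of the resulting parts. Independently for each part and each group, apply Lemma~\ref{lem:bf} to the nodes that lie in both. The options of a node are its clusters, and the functions are the contributions of these nodes to the imbalances $I_P$.

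A node has $O(L)$ copies, so it affects $t=O(L^2)$ pieces. Its contribution to $I_P$ has absolute value at most $\mu w_P^*$. Summing the errors over the $K$ groups and the $O(L)$ relevant parts, we always have
\begin{equation}\label{eq:imbalance}
|I_P|\ =\ O(K\cdot L\cdot L^2\cdot\mu)\,w_P^*\ =\ O(L^{37})\,w_P^*.
\end{equation}

Consider a bundle of weight $s$ at $a$. By \eqref{eq:groups}, the sum of $w(ab)Z_b$ over its edges consists of $K$ independent terms in $[0,2\mu s/K]$. Since $L\mu/\sqrt K=o(\gamma)$, (T2) shows that w.h.p.
\begin{equation}\label{eq:bundle}
\sum_{ab\text{ in the bundle}}w(ab)Z_b=(1\pm o(\gamma))\,s .
\end{equation}

Fix a piece $P$, and define on it
\[
w'(ab)=Z_aZ_b\,w(ab),\qquad\nu(a)=Z_a\,w_P(a),\qquad \nu(S)=\sum_{a\in S}\nu(a).
\]
The weights $w'$ are supported on chosen copies, and $\nu(a)$ is the degree that we would like $a$ to have. By \eqref{eq:bundle}, $\nu(P)>0$ and
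\begin{equation}\label{eq:degree}
w'(a)=(1\pm o(\gamma))\,\nu(a).
\end{equation}
The next lemma shows that the piece still expands after the choices.

\begin{lemma}\label{lem:expand}
W.h.p., for every set $S$ of copies in $P$ with $\nu(S)\le\nu(P)/2$, the edges of $P$ that leave $S$ have $w'$-weight at least $\gamma\,\nu(S)/4$.
\end{lemma}
\begin{proof}
Let $M$ be the normalized adjacency matrix of $P$, with entries $w(ab)/\sqrt{w_P(a)w_P(b)}$. It has eigenvalue $1$, with a unit eigenvector $\psi$ proportional to $\sqrt{w_P}$. By Cheeger's inequality~\cite{Chu97}, conductance $\phi$ implies that all other eigenvalues are at most $1-\phi^2/2$. Here this is at most $1-\gamma$.

Let $\tau=\gamma/(8\mu)$. Let $R$ be the part of the spectral decomposition of $M$ with eigenvalues in $(\tau,1-\gamma]$. Then
\[
M\preceq\psi\psi^\top+R+\tau I,\qquad0\preceq R\preceq M^2/\tau,\qquad\|R\|\le1-\gamma .
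\]
Let $\Pi_i$ be the coordinate projection onto group $i$. By \eqref{eq:groups}, $M\Pi_i\psi\le(2/K)\psi$ entrywise, and hence $\Pi_iM^2\Pi_i\psi\le(2/K)\psi$. The matrix $\Pi_iM^2\Pi_i$ is symmetric with nonnegative entries, and $\psi$ is positive. So its norm is at most $2/K$, and $\|\Pi_iR\Pi_i\|\le2/(\tau K)$.

Let $Z$ be the diagonal matrix of the values $Z_a$. The $K$ matrices $R^{1/2}\Pi_iZR^{1/2}$ are independent and positive semidefinite, and their expectations sum to $R$. Each has norm at most
\[
\mu\|R^{1/2}\Pi_iR^{1/2}\|=\mu\|\Pi_iR\Pi_i\|\le\frac{2\mu}{\tau K}=16L^{-23}.
\]
By (T2), w.h.p.\ their sum differs from $R$ by at most $L\sqrt K\cdot16L^{-23}=16L^{-6}$ in norm. Therefore
\[
\|Z^{1/2}RZ^{1/2}\|=\|R^{1/2}ZR^{1/2}\|\le1-\gamma+o(\gamma).
\]

Given $S$, let $f(a)=\one_S(a)-\nu(S)/\nu(P)$, let $u(a)=f(a)\sqrt{\nu(a)}$, and let $x=Z^{1/2}u$. Then $\|u\|^2\ge\nu(S)/2$. Also $\psi^\top x=0$, since it is proportional to $\sum_a\nu(a)f(a)$. Summing over the edges of $P$, we get
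\[
2\sum_{ab}w'(ab)f(a)f(b)\ =\ x^\top Mx\ \le\ \big(1-\gamma+o(\gamma)+\tau\mu\big)\|u\|^2\ \le\ (1-3\gamma/4)\|u\|^2 .
\]
By \eqref{eq:degree}, the weight of the cut is
\[
\sum_{ab}w'(ab)\big(f(a)-f(b)\big)^2\ =\ \sum_aw'(a)f(a)^2-x^\top Mx\ \ge\ \frac\gamma2\|u\|^2\ \ge\ \frac\gamma4\,\nu(S).\qedhere
\]
\end{proof}

\subsection{Repairing the Degrees}\label{sec:repair}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We define weights $\hat y\in[0,2\mu^2]$ on the lifts, with $\hat y(ab)=0$ whenever $Z_aZ_b=0$. The goal is that every copy $a=(v,C,\pm)$ gets total weight close to $Z_aw_C(v)$.

\myparagraph{Inactive Lifts.}
Both ends belong to nodes that lie in a single cluster, so $w(ab)=Z_a=Z_b=1$. We set $\hat y(ab)=1$, which causes no error.

\myparagraph{Pieces.}
In a piece $P$, let $a^*$ be a copy of weighted degree $w_P^*$. We spread the imbalance over the neighbors of $a^*$. Define target degrees
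\[
\theta(b)=\nu(b)-\sgn(b)\,I_P\cdot\frac{w(a^*b)Z_b}{\sum_{b'}w(a^*b')Z_{b'}},
\]
where $w(a^*b)$ is read as zero unless $a^*b$ is an edge of $P$. By construction, $\sum_b\sgn(b)\theta(b)=0$. The denominator is at least $w_P^*/2$ by \eqref{eq:bundle}, and $w(a^*b)\le1$ because $G$ is simple. So \eqref{eq:imbalance} gives
\begin{equation}\label{eq:target}
|\theta(b)-\nu(b)|=O(L^{37})\,Z_b .
\end{equation}
Since $\nu(b)\ge\delta Z_b$, this is $o(\gamma)\nu(b)$.

Give each copy $b$ the supply $h(b)=\sgn(b)(\theta(b)-w'(b))$. The supplies sum to zero, and $|h(b)|\le\gamma\nu(b)/4$ by \eqref{eq:degree} and \eqref{eq:target}. Apply Lemma~\ref{lem:expand} to the side of a cut with the smaller $\nu$-value. It shows that the $w'$-weight of every cut is at least the absolute value of the net supply on either side. By the max-flow min-cut theorem, there is a flow with these supplies in the undirected network with capacities $w'$.

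Let $\hat y(ab)$ be $w'(ab)$ plus the signed flow from the positive to the negative end of $ab$. Then $0\le\hat y\le2w'\le2\mu^2$, and every copy $b$ has $\hat y$-weight exactly $\theta(b)$ in $P$.

\myparagraph{Loose Edges.}
Let $s$ be the total weight of the loose edges directed toward a copy $a$. If $s<\delta$, set $\hat y=0$ on them. Otherwise they form a bundle, and we set
\[
\hat y(ab)=Z_aZ_b\,w(ab)\cdot\frac{s}{\sum_{b'}w(ab')Z_{b'}},
\]
with the sum taken over the bundle. These values add up to exactly $Z_as$. By \eqref{eq:bundle}, each is at most $2\mu^2w(ab)$.

\myparagraph{The Total Error.}
For a copy $a=(v,C,\pm)$, errors come from its pieces, from its incoming loose edges if they do not form a bundle, and from its outgoing loose edges. By Lemma~\ref{lem:pieces} and \eqref{eq:target},
\[
|\hat y(a)-Z_aw_C(v)|\ \le\ O(L\cdot L^{37}\mu)+\mu\delta+O(\mu^2L\delta)\ =\ O(L^{48}).
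\]
If $C=C(v)$, then $Z_aw_C(v)=\deg(v)$.

For an edge $uv$ with $C(u)=C(v)$, let $y(uv)$ be the average of $\hat y$ over its two lifts in that cluster. For all other edges, let $y(uv)=0$. Then $y\le2\mu^2\le\Lambda$.

Every component of the support lies in one cluster, which gives (i). An edge with an end outside $B$ has no shared end, which gives (ii). Finally, $y(v)$ is the average weight of the two copies of $v$ in $C(v)$. So $y(v)=\deg(v)\pm O(L^{48})$, which gives (iii). Apart from the calls to (B2) and (B3), all computations take place in sets of weak diameter $\poly(L)$.
\end{proof}

\section{The Two Rounding Lemmas}\label{sec:rounding}

The arguments of this section follow~\cite{BF81,BN16} and~\cite{GKPS06,CGPSSW18}. We include them to obtain the exact statements used above.

\begin{proof}[Proof of Lemma~\ref{lem:bf}]
Maintain a distribution $q_i$ for each item, starting from $p_i$, and extend the functions linearly to distributions. An item is \emph{undecided} if $q_i$ is not a point mass. A function is \emph{protected} if it involves more than $t$ undecided items.

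While there are undecided items, they outnumber the protected functions, by double counting. Each undecided item has at least one degree of freedom within its support. So there is a nonzero direction that stays within the supports and preserves the total mass of each $q_i$ and the values of all protected functions. Move forward or backward in this direction until a further coordinate becomes zero. Choose between the two moves at random so that the expected change is zero.

The process ends with point masses, and the marginals are $p_i$ because it is a martingale. A function keeps its initial value for as long as it is protected. After that, at most $t$ of its terms change, each by at most $2b_f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Call an integer edge weighting a \emph{rounding} of a real weighting $x$ if each of its entries and node sums is the floor or the ceiling of the corresponding value for $x$. Let $h=L+1$. For $i=h,\dots,0$, we construct a random rounding $x_i$ of $2^iz$ with $\E x_i=2^iz$. Then we take $H=x_0$.

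The incidence matrix of a bipartite graph is totally unimodular. Hence $2^hz$ is a convex combination of its roundings, and we draw $x_h$ from this combination. The adjacency matrices of $2^{-h}x_h$ and $z$ differ by at most $2n\cdot2^{-h}\le1$ in norm.

Given $x_i$ with $i\ge1$, partition the edges of odd weight into cycles and paths so that each node is an end of at most one path. All cycles are even. Along each cycle and path, add $+1$ and $-1$ alternately, with an independent uniform choice of the first sign. Then divide all weights by $2$ to obtain $x_{i-1}$. Every entry and every node sum is halved and, if it was odd, rounded up or down. So $x_{i-1}$ is a rounding of $2^{i-1}z$, and it has the right expectation.

The signed adjacency matrix of a cycle or path has norm at most $2$. Its square is therefore at most $4$ times the coordinate projection onto its nodes. A node lies on at most $2^id$ of the cycles and paths. Thus (T2) applies with $\sigma^2\le4^{-i}\cdot4\cdot2^id$, and w.h.p.\ the adjacency matrices of $2^{-(i-1)}x_{i-1}$ and $2^{-i}x_i$ differ by at most $2L\sqrt{d/2^i}$ in norm. Summing over $i$ gives $\|A_H-A_z\|=O(L\sqrt d)$.
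\end{proof}

\end{document}
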